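\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ttb}{{\tau\bar\tau}}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Canonical extensions and nef tangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a projective manifold with an affine canonical extension has nef tangent bundle. This settles the affine half of a conjecture going back to Greb--Wong and H\"oring--Peternell. More generally, the tangent bundle of a compact K\"ahler manifold is nef if and only if its canonical extension has a strictly plurisubharmonic exhaustion of at most linear growth along the fibres. Without any growth condition, we show that all rational curves on a projective manifold with a Stein canonical extension are free.
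\end{abstract}

\maketitle

\section*{\textbf{Introduction}}

Let $X$ be a compact K\"ahler manifold. A K\"ahler class $[\omega]\in H^1(X,\Omega^1_X)$ determines an affine bundle $\pi:Z=Z_{[\omega]}\to X$ modelled on the cotangent bundle, which Greb and Wong \cite{GW} call a canonical extension of $X$. They proved that $Z$ is Stein if $X$ has non-negative holomorphic bisectional curvature, and that $T_X$ is big if $X$ is projective and $Z$ is affine. Their questions led H\"oring and Peternell to conjecture that \emph{$Z$ is Stein if and only if $T_X$ is nef}, and that \emph{$Z$ is affine if and only if $T_X$ is nef and big} \cite[Conj.~1.1]{HP1}.

Both ``if'' parts are known. The affine one is \cite[Thm.~1.2]{HP1}. The Stein one is due to M\"uller \cite{Mu}, combined with Wang's theorem \cite{Wa} that the tangent bundle of a Fano manifold is big if it is nef. In the other direction, Steinness of $Z$ is known to imply that $T_X$ is pseudoeffective \cite{HP1}. Nefness has been deduced for projective surfaces, the last case being due to Denisi--H\"oring \cite{HP1,Mu,DH}, for non-uniruled projective threefolds \cite{HP1}, and, when $Z$ is affine, for Fano threefolds \cite{HP2}. In this paper we study the ``only if'' parts in arbitrary dimension.

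\subsection*{Affine canonical extensions}
We prove the affine conjecture in full: \emph{the canonical extension of a projective manifold is affine if and only if $T_X$ is nef and big}, see Theorem~\ref{t:affine}. This strengthens the bigness theorem \cite[Cor.~4.4]{GW} to a characterisation. It also reduces the prediction that such manifolds are rational homogeneous \cite[Conj.~1.1]{HP2} to the Campana--Peternell conjecture, and so confirms it up to dimension five.

\subsection*{Stein extensions of exponential type}
The affine case is deduced from an analytic statement. We say that $Z$ is Stein of exponential type if it has a strictly plurisubharmonic exhaustion that grows at most linearly along the fibres of $\pi$. Theorem~\ref{t:main} states that \emph{for a compact K\"ahler manifold, $Z$ is Stein of exponential type if and only if $T_X$ is nef}. The new implication, from $Z$ to $T_X$, uses no classification theory.

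\subsection*{Rational curves}
For rational curves we can dispense with the growth condition. By Theorem~\ref{t:free}, \emph{if $X$ is projective and $Z$ is Stein, then $T_X$ is nef on every rational curve}. In particular, $X$ has no birational Mori contraction. This was known up to dimension three, with partial results in higher dimension \cite{HP1}. The theorem also contains the result of \cite{HP2} on the quintic del Pezzo threefold, and it gives the Stein conjecture for spherical varieties.

\subsection*{Extremal discs}
An affine bundle can have affine total space although the dual of its bundle of translations is not nef \cite[\S3]{HP1}. The additional structure we use is the holomorphic symplectic form of $Z$. If $T_X$ is not nef, then $Z$ contains analytic discs whose centres lie much further out than their boundaries. We have to pull the boundaries in while keeping the centres far out. To this end we maximise a functional in which the scale of the boundary is a variable. The Lagrange multiplier of an extremal disc is a holomorphic $1$-form along it. The symplectic form turns it into a deformation that is almost a rescaling of the fibres, and the maximum principle applied to this deformation does the rest.

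That extremal discs lift holomorphically to the cotangent bundle is an idea of Lempert \cite{Le}. Its twisted version underlies the work of Semmes \cite{Se} and Donaldson \cite{Do}. We also rely on Poletsky's theory of disc functionals, in the form given by Magn\'usson \cite{Ma}.

\subsection*{Future directions}
We do not prove the Stein conjecture without a growth condition. By Theorem~\ref{t:main}, what remains of it is equivalent to a positive answer to the following.

\begin{question}
If a canonical extension of a compact K\"ahler manifold is Stein, is it Stein of exponential type?
\end{question}

Remark~\ref{r:growth} locates the point where our argument needs the growth condition.

\section{\textbf{Preliminaries}}

Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold and $Z=Z_{[\omega]}$. As in \cite{GW}, $\PP E$ is the bundle of lines in $E$. Thus $T_X$ is nef if and only if $\OO_{\PP\Omega^1_X}(1)$ is nef.

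\subsection{Canonical extensions}
Suppose that $\omega=i\partial\bar\partial\varphi$ on a chart with coordinates $z_j$. Over this chart $Z$ has holomorphic coordinates $(z,p)$. Replacing $\varphi$ by $\varphi+h+\bar h$, with $h$ holomorphic, replaces $\sum p_j\,dz_j$ by $\sum p_j\,dz_j+dh$. Hence, writing $\varphi_j=\partial\varphi/\partial z_j$, the forms
\[
\xi=\sum (p_j-\varphi_j)\,dz_j ,\qquad \Theta=\sum dp_j\wedge dz_j
\]
are globally defined on $Z$. The form $\Theta$ is holomorphic symplectic. The form $\xi$ is smooth and identifies $Z$ with $T^*X$ as a real manifold. We put $N=|\xi|^2_\omega$, a smooth exhaustion of $Z$.

The manifold $Z$ lies in the total space of the extension $0\to\Omega^1_X\to W\to\OO_X\to0$ defined by $[\omega]$, and $1+N$ is the squared norm of a Hermitian metric on $W$. As the curvature of this metric is bounded, there is $c_0>0$ with
\begin{equation}\label{e:qpsh}
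i\partial\bar\partial\log(1+N)\geq -c_0\,\pi^*\omega .
\end{equation}

\begin{defn}
We call $Z$ \textbf{Stein of exponential type} if it carries a smooth strictly plurisubharmonic exhaustion $\psi$ with $\psi\le C(1+|\xi|)$ for some constant $C$.
\end{defn}

This holds if $Z$ has a closed embedding $w:Z\to\C^m$ with $|w|\le Ce^{C|\xi|}$, since we may take $\psi=\log(1+|w|^2)$. If $X$ is projective, then $Z$ is an algebraic variety by GAGA, and ``affine'' always refers to this algebraic structure.

\subsection{Analytic discs}
Let $\Delta$ be the unit disc, and let $\oint$ denote the mean value over the unit circle. A \emph{disc} is a holomorphic map defined on $\Delta$. It is \emph{closed} if it extends holomorphically to a neighbourhood of $\overline\Delta$. For a disc $f$ in $X$ we set
\[
A(f)=\frac1\pi\int_\Delta\log\frac1{|\zeta|^2}\,|f'(\zeta)|^2_\omega\in[0,\infty],
\]
where the integral is taken with respect to Lebesgue measure and $|v|^2_\omega=\sum\varphi_{j\bar k}v_j\bar v_k$. If $f$ is closed and $\varphi$ is a potential near its image, then $A(f)=\oint\varphi(f)-\varphi(f(0))$. For a disc $F$ in $Z$ we write $A(F)=A(\pi\circ F)$.

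Suppose that $Z$ is Stein. We fix a closed embedding $Z\subset\C^m$ and a holomorphic retraction $\varrho$ of a neighbourhood onto $Z$ \cite{DG}. A disc $F$ in $Z$ is \emph{bounded} if it is bounded in $\C^m$. It then has boundary values in $Z$ almost everywhere. If $u$ is a bounded holomorphic section of $F^*T_Z$, then for small $\tau\in\C$ the maps
\begin{equation}\label{e:family}
F_\tau=\varrho(F+\tau u)
\end{equation}
are bounded discs. They depend holomorphically on $\tau$, and $\partial_\tau F_\tau=u$ at $\tau=0$.

\begin{lem}\label{l:A}
If $A(F)<\infty$, then $A(F_\tau)$ is a smooth function of $\tau$, and at $\tau=0$
\[
A_\tau=\xi(u(0))-\oint\xi(u),\qquad A_\ttb=\oint|\pi_*u|^2_\omega-|\pi_*u(0)|^2_\omega .
\]
\end{lem}

\begin{proof}
Denote $\partial_\tau$ by a dot. Locally $|(\pi F_\tau)'|^2_\omega=\partial_\zeta\partial_{\bar\zeta}\,\varphi(\pi F_\tau)$. Since $\sum p_j\dot z_j$ is holomorphic in $\zeta$, the $\tau$-derivative of this function is
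\[
\partial_\zeta\partial_{\bar\zeta}\sum\varphi_j\dot z_j=-\partial_\zeta\partial_{\bar\zeta}\,\xi(\dot F_\tau).
\]
Jensen's formula gives the first identity, at every small $\tau$, for the discs $F_\tau(r\,\cdot)$ with $r<1$. We integrate in $\tau$ and let $r\to1$, using monotone convergence on the left and dominated convergence on the right. The second identity follows from $\partial_{\bar\tau}\,\xi(\dot F_\tau)=-|\pi_*\dot F_\tau|^2_\omega$.
\end{proof}

\subsection{Nefness in terms of discs}
We write a disc in $T^*X$ as a pair $(f,\eta)$, where $\eta$ is a holomorphic section of $f^*\Omega^1_X$.

\begin{lem}\label{l:nonnef}
If $T_X$ is not nef, then there is $\eps>0$ such that $\log(1+|\eta(0)|^2)-\eps A(f)$ is unbounded above on the set of closed discs $(f,\eta)$ with $|\eta|\le1$ on the unit circle.
\end{lem}

\begin{proof}
Put $\ell=\log(1+|\eta|^2)$, a function on $T^*X$. Suppose that for a given $\eps$ the quantity is bounded above by $C$. For an arbitrary closed disc $(f,\eta)$, choose a polynomial $h$ with $\ell\le2\operatorname{Re}h\le\ell+1$ on the circle. Applying the bound to $(f,e^{-h}\eta)$ and using $\operatorname{Re}h(0)\geq0$, we obtain
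\[
\ell(\eta(0))\le \eps A(f)+\oint\ell(\eta)+C+1 .
\]
By \cite[Thm.~1.1]{Ma}, the infimum of $\eps A(f)+\oint\ell(\eta)$ over the closed discs with a given centre is the value there of the largest $\eps\omega$-plurisubharmonic function $U\le\ell$ on $T^*X$. Therefore $U-\ell$ is bounded.

The form $i\partial\bar\partial\ell$ extends to a smooth representative of $2\pi c_1(\OO(1))$ on $\PP(\Omega^1_X\oplus\OO_X)$, and $U-\ell$ extends across the hypersurface at infinity as a quasi-plurisubharmonic function. So the class $2\pi c_1(\OO(1))+\eps[\omega]$ contains a closed positive current with bounded potentials. By Demailly's regularisation theorem \cite{De}, such a class is nef. If this holds for all $\eps>0$, then $\OO(1)$ is nef, and so is its restriction to $\PP\Omega^1_X$.
\end{proof}

\subsection{A variational principle}
We use the following case of the Borwein--Preiss principle \cite{BP}, see also \cite[Thm.~2.5.2]{BZ}.

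\begin{thm}\label{t:BP}
Let $E$ be a closed bounded subset of a Hilbert space. Let $J:E\to[-\infty,\infty)$ be upper semicontinuous, bounded above and not identically $-\infty$. For every $\lambda>0$ there is a countable convex combination $G$ of points of $E$ such that $J-\lambda\|\cdot-\,G\|^2$ attains its maximum on $E$.
\end{thm}

\section{\textbf{Extremal discs in canonical extensions}}

In this section $Z$ is assumed to be Stein.

\subsection{The functional}
We fix an open set $M\subset X$, an exhaustion $\beta\geq1$ of $M$ and a class $\CC$ of bounded discs in $Z$, of one of two kinds.
\begin{itemize}
\item[(I)] $M=X$, $\beta=1$, and $\CC$ is the class of all bounded discs.
\item[(II)] $X\subset\PP^k$ is projective, $M=X\cap\{x_i\neq0\}$ is non-empty, and $\beta=|x|/|x_i|$. For a fixed integer $d\geq1$, the class $\CC$ consists of the bounded discs $F$ for which $\pi F$ has a bounded holomorphic lift $\hat f:\Delta\to\C^{k+1}\setminus\{0\}$ whose $i$-th component is a Blaschke product of degree at most $d$.
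\end{itemize}
Case (II) is needed only in Section~\ref{s:rat}. On $\pi^{-1}(M)$ we put
\[
N_M=\beta^{-4}N,\qquad P=N_M+\beta^2 .
\]
The sublevel sets of $P$ are compact, and $P$ is bounded on the boundary values of each $F\in\CC$. Let $\CC_R$ be the set of $F\in\CC$ with $P(F)\le R^2$ almost everywhere on the circle. By the maximum principle, all these discs lie in one compact subset of $Z$.

\begin{lem}\label{l:class}
The set $\CC_R$ is closed in the Hardy space $H^2(\Delta,\C^m)$. If $F\in\CC$, then the discs \eqref{e:family} belong to $\CC$ for small $\tau$.
\end{lem}

\begin{proof}
An $H^2$-convergent sequence converges locally uniformly on $\Delta$, and a subsequence converges almost everywhere on the circle. This settles case (I).

In case (II) we have $|\hat f|=\beta$ on the circle, so the lifts of discs in $\CC_R$ are bounded by $R$. We may pass to a locally uniform limit of the lifts. Its $i$-th component is a Blaschke product of degree at most $d$. Dividing by a Blaschke factor removes the common zeros and gives a lift of the limit disc.

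A disc $F\in\CC$ maps some annulus $r\le|\zeta|<1$ into a compact subset of $\pi^{-1}(M)$. So does $F_\tau$, and it meets $\{x_i=0\}$ with the same total multiplicity. If $B$ is the Blaschke product with these zeros, then $Bx/x_i$ is a lift as required.
\end{proof}

Fix $\eps>0$ and $0<\gamma\le\frac12$. For parameters $K\geq1$ and $\delta,t_1\in(0,1]$ we set
\[
q(Y)=(1+Y)^\gamma,\qquad a(Y)=\log\frac{1+Y}{1+Y/K}\qquad(Y\geq0).
\]
Then $0\le a\le\log K$, $0\le a'\le(1+Y)^{-1}$ and $|a''|\le(1+Y)^{-2}$. On $\CC\times(0,t_1]$ we define
\[
I(F,t)=a\bigl(tN(F(0))\bigr)-\eps A(F)-\oint\bigl[q(tN_M(F))+\beta(F)\bigr]+\frac t{t_1}+\delta\log t .
\]
Its supremum $S$ is finite, and
\begin{equation}\label{e:centre}
I(F,t)\le\log\bigl(1+N(F(0))\bigr)+1 .
\end{equation}
As $t\to0$, the functional sees the discs in the untwisted cotangent bundle.

\begin{lem}\label{l:start}
Let $(f,\eta)$ be a closed disc in $T^*X$ with $|\eta|\le1$ and $\beta(f)\le\beta_0$ on the circle. In case \emph{(II)}, assume that $f$ meets $\{x_i=0\}$ at most $d$ times, counted with multiplicity. Then for any $t_1$ we can choose $K$ and $\delta$ so that
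\[
S\geq\log(1+|\eta(0)|^2)-\eps A(f)-\beta_0-4 .
\]
\end{lem}

\begin{proof}
An affine bundle over a disc has a holomorphic section, so $f$ lifts to a closed disc $F_0$ in $Z$. The discs $F^t=F_0+t^{-1/2}\eta$ belong to $\CC$, and $tN(F^t)\to|\eta|^2$ uniformly as $t\to0$. Take $K=1+|\eta(0)|^2$. As $\log2+\sqrt2<3$, for some small $t$ we have
\[
I(F^t,t)-\delta\log t\geq\log(1+|\eta(0)|^2)-\eps A(f)-\beta_0-3 .
\]
Now choose $\delta$ with $\delta\log t\geq-1$.
\end{proof}

The main point of the paper is that $S$ is nevertheless almost attained at the fixed scale $t=t_1$.

\begin{prop}\label{p:key}
Let $t_1$ be sufficiently small, in terms of $X,\omega,M,\eps$ and $\gamma$ only. Then for all $K$ and $\delta$ there is $F\in\CC$ with
\[
I(F,t_1)\geq S-1\qquad\text{and}\qquad\oint q(t_1N_M(F))\le1+3/\gamma .
\]
\end{prop}

For the rest of this section, $C$ denotes constants depending only on $X,\omega,M,\eps$ and $\gamma$.

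\subsection{A local estimate}
The vector dual to $\xi$ under $\Theta$ is the radial vector in the fibres. The next lemma estimates the effect of a perturbation of it.

\begin{lem}\label{l:local}
Let $\kappa,\kappa'\geq0$, $0<t\le1$, and $\sigma\in\C$ with $|\sigma|\le1$. At a point of $\pi^{-1}(M)$, define a tangent vector $v$ and a number $\mu$ by
\[
\iota_v\Theta=\xi-\kappa\,\partial N_M-\kappa'\,\partial\beta,\qquad\mu=\kappa+\kappa^2(1+N_M).
\]
Consider a holomorphic curve, with parameter $\tau$, that passes through this point with velocity $\sigma v$ at $\tau=0$. Along it put $Y=t|e^{-\tau}|^2N_M$. Then at $\tau=0$
\begin{align*}
\textup{(a)}&& |Y_\ttb|+\frac{|Y_\tau|^2}{1+Y}&\le C(1+Y)\bigl(|\sigma-1|^2+|\sigma|(\mu+t\kappa'^2)\bigr),\\
\textup{(b)}&& |\beta_\ttb|+|\pi_*\sigma v|^2_\omega&\le C|\sigma|^2\mu,\\
\textup{(c)}&& |P_\ttb|+\frac{|P_\tau|^2}{P}&\le CP\,|\sigma|^2(1+\mu+\kappa'^2).
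\end{align*}
\end{lem}

\begin{proof}
Let $x\in M$ be the base point. Take a chart from a fixed finite atlas of relatively compact charts with potentials, and multiply its coordinates by $\beta(x)^2$. Write $N_M=\sum h^{j\bar k}\xi_j\bar\xi_k$ in the new coordinates. In the old coordinates, the derivatives of $\log\beta$ of order $\nu=1,2$ at $x$ are $O(\beta(x)^\nu)$. Consequently, in the new ones the following are bounded at $x$, uniformly in $x$: the matrices $h$ and $h^{-1}$, the first and second derivatives of $h$ and $\beta$, and the second and third derivatives of $\varphi$.

Abbreviate $n=N_M$. We have $\iota_v\Theta=v_p\,dz-v_z\,dp$ and $\partial n=\sum h^{j\bar k}\bar\xi_k\,dp_j+O(1+n)\,dz$. Hence
\begin{equation}\label{e:v}
v_z=O(\kappa\sqrt n),\qquad v_p=\xi+O\bigl(\kappa(1+n)+\kappa'\bigr).
\end{equation}
This proves (b). Put $u=\sigma v$. Since $z$ and $p$ are holomorphic in $\tau$, the vector $\hat\xi=e^{-\tau}(p-\partial\varphi)$ satisfies
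\[
\hat\xi_\tau=u_p-\xi+O(|u_z|),\qquad\hat\xi_{\bar\tau}=O(|u_z|),\qquad\hat\xi_\ttb=O(|u_z|+|u_z|^2).
\]
Differentiating $Y=t\,h(\hat\xi,\hat\xi)$, we find that the left side of (a) is at most
\[
Ct\bigl(|u_p-\xi|^2+(1+n)|u_z|^2+\sqrt n\,|u_z|\bigr).
\]
Now (a) follows from \eqref{e:v} and $t(1+n)\le1+Y$. The same computation without the factor $e^{-\tau}$ bounds the left side of (c) by $C(|u_p|^2+P|u_z|^2)$. As $1+n\le P$, this gives (c).
\end{proof}

\subsection{Proof of Proposition~\ref{p:key}}\mbox{}

\smallskip\noindent\emph{Step 1: an extremal disc.}
To obtain a maximiser we insert a distant wall. For $R>1$ and $P<R^2$ put
\[
y=\frac P{R^2-P},\qquad b=Ry,
\]
and let $b=+\infty$ for $P\geq R^2$. The derivatives of $b$ with respect to $P$ satisfy
\begin{equation}\label{e:b}
b'=\frac{(1+y)^2}R,\qquad Pb'^2=y(1+y)^3,\qquad Pb'=b(1+y),\qquad P^2b''=2by(1+y).
\end{equation}
Let $I_R=I-\oint b(F)$, and let $S_R$ be its supremum. For each $F\in\CC$ we have $\oint b(F)\to0$ as $R\to\infty$, so $S_R\to S$. We take $R$ large. Constants $C_R$ may also depend on $R$, on the embedding and on $\varrho$, but not on $\lambda$ below.

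By Fatou's lemma, $F\mapsto\max_tI_R(F,t)$ is upper semicontinuous on $\CC_R$ for the $H^2$-norm. By Lemma~\ref{l:class} and Theorem~\ref{t:BP}, for every $\lambda\in(0,1)$ there is a holomorphic map $G:\Delta\to\C^m$ with $|G|\le C_R$ such that
\[
J=I_R-\lambda\oint|F-G|^2
\]
attains its maximum on $\CC_R\times(0,t_1]$, say at $(F,t)$. Then $I_R(F,t)\geq S_R-C_R\lambda$. Since $I\le S$, it follows that
\begin{equation}\label{e:small}
\oint b(F)\le S-S_R+C_R\lambda .
\end{equation}
We take $R$ so large, and then $\lambda$ so small, that the right side is at most $1$. Then $I(F,t)\geq S-1$. Because of the term $\delta\log t$, this forces $t\geq t_0$ for some $t_0>0$ independent of $R$ and $\lambda$.

Write $Y=tN_M(F)$ on the circle and $Y_0=tN(F(0))$. Since $t$ may be decreased, we have $t\,\partial_tJ\geq0$, that is,
\[
\oint Yq'(Y)\le Y_0a'(Y_0)+t/t_1+\delta\le3 .
\]
As $Yq'\geq\gamma(q-1)$, we obtain
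\begin{equation}\label{e:q}
\oint q(Y)\le1+3/\gamma .
\end{equation}
It remains to show that $t=t_1$. Assume from now on that $t<t_1$.

\smallskip\noindent\emph{Step 2: the first variation.}
By \eqref{e:small}, $\log(1+y)$ is integrable on the circle. Let $\chi$ be the outer function with $|\chi|=(1+y)^{-2}$ on the circle and $\chi(0)>0$. Let $u_0$ be a bounded holomorphic section of $F^*T_Z$, and form the family \eqref{e:family} with $u=\chi u_0$. On the circle, for small $\tau$, we have $R^2-P(F_\tau)\geq\frac12(R^2-P(F))$, and the first two $\tau$-derivatives of $b(F_\tau)$ are uniformly bounded. Hence $F_\tau\in\CC_R$, and we may differentiate $J$ twice under the integral sign.

By Lemma~\ref{l:A}, the vanishing of $\partial_\tau J(F_\tau,t)$ at $\tau=0$ reads
\begin{equation}\label{e:EL}
\oint\theta(\chi u_0)=\theta_0\bigl(\chi(0)u_0(0)\bigr).
\end{equation}
Here the covectors $\theta$ along the boundary and $\theta_0$ at the centre are
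\[
\theta=\xi-\kappa\,\partial N_M-\kappa'\,\partial\beta-\tfrac\lambda\eps\langle\,\cdot\,,F-G\rangle,\qquad\theta_0=\xi-\kappa_0\,\partial N,
\]
with
\[
\eps\kappa=tq'(Y)+b',\qquad\eps\kappa'=1+2\beta b',\qquad\eps\kappa_0=ta'(Y_0).
\]
Note that $\chi\theta$ is bounded, by \eqref{e:b}. Let $e_j$ be the standard basis of $\C^m$, and apply \eqref{e:EL} to $u_0=\zeta^\nu d\varrho_F(e_j)$ for $\nu\geq0$. We see that the bounded function $\chi\theta(d\varrho_Fe_j)$ has no negative Fourier coefficients, and that its mean is $\chi(0)\theta_0(d\varrho_{F(0)}e_j)$. Thus $\chi\theta$ extends to a bounded holomorphic section of $F^*\Omega^1_Z$, with value $\chi(0)\theta_0$ at the origin.

Put $\sigma=\chi^2$, and let $u$ be the holomorphic section of $F^*T_Z$ with $\iota_u\Theta=\sigma\theta$. It is $\chi$ times a bounded holomorphic section, so it is one of the variations just considered. Since $|\sigma|\le1$, and $\log\sigma(0)=\oint\log|\sigma|$, we have
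\begin{equation}\label{e:sigma}
|\sigma(0)-1|^2\le\oint|\sigma-1|^2\le2(1-\sigma(0))\le8\oint\log(1+y)\le\frac8R\oint b .
\end{equation}

\smallskip\noindent\emph{Step 3: the second variation.}
We deform the disc along this $u$ and change the scale at the same time. That is, we consider
\[
j(\tau)=J\bigl(F_\tau,\,t|e^{-\tau}|^2\bigr),
\]
and estimate $j_\ttb(0)$ from below.

On the circle $u=\sigma v+\lambda\sigma v'$, where $v$ is as in Lemma~\ref{l:local} and $|v'|\le C_R$. The mixed second derivative of each boundary integrand is a polynomial of degree at most two in $(u,\bar u)$. Its coefficients are bounded by $C_R$, except for the integrand $b$, where they are bounded by $C_R(1+y)^3$. Moreover, $|\sigma|=(1+y)^{-4}$ and $|\sigma v|\le C_R(1+y)^{-2}$. So replacing $u$ by $\sigma v$ causes an error of at most $C_R\lambda$. The term $\lambda\oint|F_\tau-G|^2$ also contributes at most $C_R\lambda$.

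Because $\gamma\le\frac12$, we have
\begin{equation}\label{e:growth}
(tq')^2(1+N_M)\le t(1+Y)q'^2\le t .
\end{equation}
Together with \eqref{e:b}, this gives $\mu\le Ct+C(1+y)^3(R^{-1}+y)$ and $\kappa'^2\le C+Cy(1+y)^3$. Therefore
\[
|\sigma|(\mu+t\kappa'^2)\le C(t+R^{-1}+y),\qquad|\sigma|^2(1+\mu+\kappa'^2)\le C(1+y)^{-4}.
\]
We now apply Lemma~\ref{l:local} to each term of $J$.
\begin{itemize}
\item As $q$ is concave and $(1+Y)q'\le q$, part (a) gives
\[
q(Y)_\ttb\le Cq(Y)\bigl(|\sigma-1|^2+t+R^{-1}+y\bigr).
\]
We have $q(Y)\le\sqrt P\le R$. By \eqref{e:q} and \eqref{e:sigma}, the mean of the right side is at most $C(t+R^{-1}+\oint b)$.
\item By part (b) and Lemma~\ref{l:A}, the terms $\oint\beta$ and $\eps A$ contribute at most $C(t+R^{-1}+\oint y)$.
\item By part (c) and \eqref{e:b}, $b_\ttb\le C(Pb'+P^2b'')(1+y)^{-4}\le Cb$.
\item At the centre we use the lemma in case (I), with $\kappa=\kappa_0$ and $\kappa'=0$, so that $\mu\le Ct$. The bounds on $a'$ and $a''$ give $|a(Y_0)_\ttb|\le C(|\sigma(0)-1|^2+t)$, and \eqref{e:sigma} applies.
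\item The term $t|e^{-\tau}|^2/t_1$ contributes $t/t_1$, and $\delta\log(t|e^{-\tau}|^2)$ is harmonic.
\end{itemize}
Adding up and using \eqref{e:small}, we find a constant $C_1$, depending only on $X,\omega,M,\eps$ and $\gamma$, with
\[
j_\ttb(0)\geq\Bigl(\frac1{t_1}-C_1\Bigr)t-C_1\bigl(R^{-1}+S-S_R\bigr)-C_R\lambda .
\]
Suppose that $t_1\le1/(C_1+1)$. Then the first term is at least $t_0$. Taking $R$ large and then $\lambda$ small, we get $j_\ttb(0)>0$. This is impossible, since $j$ has a local maximum at $0$. Hence $t=t_1$. \qed

\begin{rmk}\label{r:growth}
The inequality \eqref{e:growth} says that the deformation moves the boundary of $\pi F$ with speed $O(\sqrt t)$, apart from the effect of the wall. It fails if $q(Y)$ grows faster than $\sqrt Y$. For this reason the proposition controls the mean of $|\xi|$ on the boundary, but not its supremum.
\end{rmk}

\section{\textbf{Nefness of the tangent bundle}}

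\subsection{Stein extensions of exponential type}

\begin{thm}\label{t:main}
Let $X$ be a compact K\"ahler manifold, and let $Z$ be the canonical extension defined by any K\"ahler class. Then $Z$ is Stein of exponential type if and only if $T_X$ is nef.
\end{thm}

\begin{proof}
Let $\psi\le C(1+|\xi|)$ be a strictly plurisubharmonic exhaustion, so that $Z$ is Stein. Suppose that $T_X$ is not nef. We work in case (I), with $\gamma=\frac12$, with $\eps$ from Lemma~\ref{l:nonnef}, and with $t_1$ from Proposition~\ref{p:key}. By Lemmas~\ref{l:nonnef} and \ref{l:start}, suitable choices of $K$ and $\delta$ make $S$ arbitrarily large. Proposition~\ref{p:key} and \eqref{e:centre} then provide bounded discs $F_\nu$ with
\[
N(F_\nu(0))\to\infty,\qquad\oint|\xi(F_\nu)|\le7/\sqrt{t_1}.
\]
But then $\psi(F_\nu(0))\le\oint\psi(F_\nu)$ is bounded above, which is absurd for an exhaustion.

For the converse, we keep track of growth in M\"uller's description of $Z$. Let $T_X$ be nef. We may pass to a finite \'etale cover of $X$, since an exhaustion can be summed over the fibres of the induced cover of $Z$. By \cite[\S\S2--3]{Mu}, we may then assume that $X=(\C^g\times V)/\Gamma$ and
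\[
Z\cong(Z_{\C^g}\times Z_V)/\Gamma
\]
as affine bundles. Here $V$ is a Fano manifold with nef tangent bundle, the lattice $\Gamma$ acts on $Z_V$ by affine bundle automorphisms, and $Z_{\C^g}$ is defined by a flat metric. By the proof of \cite[Prop.~2.13]{GW}, there are coordinates $s\in\C^{2g}$ on $Z_{\C^g}$, affine along the fibres, in which $\Gamma=\mathbb Z^{2g}$ acts by translation.

The bundle $T_V$ is big by \cite[Thm.~A]{Wa}, so $Z_V$ is affine by \cite[Thm.~1.2]{HP1}. For large $l$, the regular functions of degree at most $l$ along the fibres give a closed embedding $w:Z_V\to\C^m$. This embedding is equivariant for a linear action of $\Gamma$ on $\C^m$. Write the generators of $\Gamma$ as $\exp L_j$ with commuting matrices $L_j$. Then the functions
\[
e^{\pm2\pi is_j},\qquad\exp\Bigl(-\sum s_jL_j\Bigr)w
\]
are $\Gamma$-invariant and define a closed embedding of $Z$. Over a compact subset of $\C^g\times V$ that covers $X$, we have $|s|\le C(1+|\xi|)$ and $|w|\le C(1+|\xi|)^l$. So these functions are $O(e^{C|\xi|})$.
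\end{proof}

\subsection{Affine canonical extensions}

\begin{thm}\label{t:affine}
Let $X$ be a projective manifold, and let $Z$ be the canonical extension defined by any K\"ahler class. Then $Z$ is affine if and only if $T_X$ is nef and big. In particular, affineness does not depend on the K\"ahler class, and it implies that $X$ is Fano.
\end{thm}

\begin{proof}
Regular functions on $Z$ have polynomial growth in $|\xi|$. So if $Z$ is affine, it is Stein of exponential type, and $T_X$ is nef by Theorem~\ref{t:main}. It is big by \cite[Cor.~4.4]{GW}. The converse is \cite[Thm.~1.2]{HP1}.

For the last claim we use two results of \cite[\S\S2--3]{DPS} on manifolds with nef tangent bundle: if $c_1(X)^{\dim X}=0$, then all Chern numbers vanish, and otherwise $X$ is Fano. The first alternative is excluded, because a nef and big bundle has non-zero top Segre class.
\end{proof}

The proof of this theorem does not depend on \cite{Wa}. The Campana--Peternell conjecture predicts that Fano manifolds with nef tangent bundle are rational homogeneous. It is known up to dimension five, see \cite{Ka} and the references there. Hence we obtain the following.

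\begin{cor}
A projective manifold of dimension at most five has an affine canonical extension if and only if it is rational homogeneous. \qed
\end{cor}

The same holds in every dimension in which the Campana--Peternell conjecture is true. Dimension six is treated in the recent preprint \cite{OA}.

\section{\textbf{Rational curves}}\label{s:rat}

Recall that a non-constant map $g:\PP^1\to X$ is \emph{free} if $g^*T_X$ is nef.

\begin{thm}\label{t:free}
Let $X$ be a projective manifold. If $Z_{[\omega]}$ is Stein for some K\"ahler class, then every rational curve on $X$ is free.
\end{thm}

We embed $X$ in $\PP^k$ so that it lies in no hyperplane, and we fix $d\geq1$. For $0\le i\le k$, let $M_i$, $\beta_i$ and $\CC_i$ be the data of case (II). For discs of bounded degree, bounds in the mean give uniform bounds on a smaller circle.

\begin{lem}\label{l:restrict}
Let $Z$ be Stein. There are constants $C_2,e\geq1$, depending only on $X\subset\PP^k$, $\omega$ and $d$, with the following property. Let $F\in\CC_i$, and put
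\[
L=\oint\beta_i(F),\qquad\Lambda=\oint\log(1+N_{M_i}(F)).
\]
Then there are $r\in(0,1)$ and $j$ such that $F(r\,\cdot)\in\CC_j$ and, on the circle $|\zeta|=r$,
\[
\beta_j(F)\le C_2,\qquad1+N(F)\le C_2\exp(3\Lambda)\,L^e .
\]
\end{lem}

\begin{proof}
Let $\hat f=\sum\alpha_\nu\zeta^\nu$ be the lift from the definition of $\CC_i$. Then $|\alpha_\nu|\le L$ for all $\nu$. Blaschke products of degree at most $d$ form a compact family for locally uniform convergence, and none of them vanishes to order greater than $d$ at $0$. Hence $\max_{\nu\le d}|\alpha_\nu|\geq c$. Here and below, $c>0$ denotes constants with the same dependence as $C_2$.

Put $\vartheta=1/(4\sqrt{k+1})$ and $m(r)=\max_{\nu\le d}|\alpha_\nu|r^\nu\geq cr^d$. For $r\le r_0$, with a suitable $r_0=c/L\le\frac12$, we have
\[
\sum_{\nu>d}|\alpha_\nu|r^\nu\le2Lr^{d+1}\le\vartheta\,m(r).
\]
Any two of the non-zero terms $|\alpha_\nu|r^\nu$ with $\nu\le d$ are within a factor $d/\vartheta$ of each other only for $\log r$ in an interval of length at most $2\log(d/\vartheta)$. So there are $r\in[cr_0,r_0]$ and $l\le d$ with
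\[
\sum_{\nu\neq l}|\alpha_\nu|r^\nu\le2\vartheta\,|\alpha_l|r^l,\qquad|\alpha_l|r^l=m(r).
\]
Choose $j$ such that the $j$-th component of $\alpha_l$ has modulus at least $4\vartheta|\alpha_l|$. By Rouch\'e's theorem, $\hat f_j$ has exactly $l\le d$ zeros in $|\zeta|<r$. On the circle $|\zeta|=r$ we have $|\hat f|\le C_2|\hat f_j|$ and $|\hat f|\geq cL^{-d}$. In particular, $F(r\,\cdot)\in\CC_j$.

By \eqref{e:qpsh}, there is a constant $c_1>0$, depending only on $X\subset\PP^k$ and $\omega$, such that
\[
U=\log(1+N(F))+c_1\log|\hat f|
\]
is subharmonic. It is bounded above, and on the unit circle
\[
0\le U\le\log(1+N_{M_i})+(4+c_1)\log\beta_i .
\]
The Poisson inequality and the concavity of the logarithm give $U\le3\Lambda+3(4+c_1)\log L$ for $|\zeta|\le\frac12$. The claim follows with $e=12+3c_1+dc_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:free}]
Suppose that $g:\PP^1\to X$ is not free, and let $d=\deg g^*\OO(1)$. Then $g^*\Omega^1_X$ has a line subbundle of positive degree. So it has a section $\eta$ with $\eta(\infty)=0$ and $\eta(0)\neq0$. Choose $i_0$ with $g(\infty)\in M_{i_0}$, and for large $\rho$ consider the closed discs
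\[
f_\rho(\zeta)=g(\rho\zeta),\qquad\eta_\rho(\zeta)=\rho\,\eta(\rho\zeta).
\]
After scaling $\eta$, we have $|\eta_\rho|\le1$ on the unit circle, and $\beta_{i_0}(f_\rho)$ is bounded there independently of $\rho$. Since $A(f_\rho)=O(\log\rho)$, there is $\eps>0$ with
\[
\log(1+|\eta_\rho(0)|^2)-\eps A(f_\rho)\to\infty .
\]

Put $\gamma=1/(2e)$, with $e$ from Lemma~\ref{l:restrict}. Choose $t_1$ so that Proposition~\ref{p:key} applies to all the classes $\CC_i$, and denote the corresponding functionals and suprema by $I_i$ and $S_i$. By Lemma~\ref{l:start}, we can make $S_{i_0}$ arbitrarily large by choosing $K$ and $\delta$. In what follows, $C$ denotes constants independent of $K$ and $\delta$.

Let $i$ be an index for which $S_i$ is largest, and let $F\in\CC_i$ be given by Proposition~\ref{p:key}. Its bound on $\oint q$ implies $\Lambda\le C$. Lemma~\ref{l:restrict} therefore gives a disc $F'=F(r\,\cdot)\in\CC_j$ whose boundary satisfies $\beta_j\le C$ and $1+N\le CL^e$. In particular, $q(t_1N_{M_j})\le C\sqrt L$ on this boundary. The discs $F$ and $F'$ have the same centre, and $A(F')\le A(F)$. Hence
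\[
S_i\geq S_j\geq I_j(F',t_1)\geq I_i(F,t_1)+L-C\sqrt L\geq S_i-1+L-C\sqrt L .
\]
It follows that $L\le C$.

So the boundary of the closed disc $F'$ lies in a compact subset of $Z$ that is independent of $K$ and $\delta$. By \eqref{e:centre}, its centre leaves every compact set as $S_i\to\infty$. This contradicts the maximum principle for the coordinates of $Z\subset\C^m$.
\end{proof}

\begin{cor}
Let $X$ be a projective manifold with a Stein canonical extension.
\begin{itemize}
\item[(a)] Every Mori contraction of $X$ is of fibre type.
\item[(b)] If a connected solvable linear algebraic group acts on $X$ with finitely many orbits, for instance if $X$ is toric or spherical, then $T_X$ is nef.
\end{itemize}
\end{cor}

\begin{proof}
A Mori contraction contracts a rational curve. This curve is free, so its deformations cover a dense subset of $X$, and they are all contracted. This proves (a).

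For (b), suppose that $\OO_{\PP\Omega^1_X}(1)$ has negative degree on some curve. Borel's fixed point theorem, applied to the Chow variety, gives an invariant irreducible curve of negative degree. This curve is not contained in a fibre, so its image in $X$ is an invariant curve. As there are only finitely many orbits, the image is the closure of an orbit, and hence rational. Its normalisation is not free, contradicting Theorem~\ref{t:free}.
\end{proof}

\end{document}
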